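\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Stat}{\mathrm{Static}}
\newcommand{\Adap}{\mathrm{Adaptive}}
\renewcommand\labelenumi{(\roman{enumi})}

\begin{document}
\title{Network Targeting without Feedback:\\ The Adaptivity Gap of Influence Maximization\\ Is Below 4.17}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
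A planner who seeds an innovation in a network can choose all seeds in advance, or choose them one at a time after watching each cascade. For the independent cascade model with full-adoption feedback, we show that the second option raises expected adoption by a factor of at most $(1+2^{2/3})^{3/2}<4.17$, on every directed network and for every budget. This answers the open question of whether the adaptivity gap is bounded, with a constant within a factor $1.6$ of the known lower bound $2.618$. The best upper bound in the literature grows as $\log N/\log\log N$ in the number $N$ of units. Our guarantee holds for each unit separately, extends to unequal budgets and to matroid constraints, and is attained up to any additive error by a polynomial-time static rule. The proof rests on an entropy inequality for the network that remains after one round of random seeding.
\end{abstract}

\section{Introduction}

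Programs that rely on word of mouth must decide whom to approach first. This decision arises in microfinance \citep{banerjee}, public health campaigns \citep{yadav}, and marketing \citep{domingos}. The standard formulation is the influence maximization problem of \citet{kkt}: a planner treats a limited number of units, and adoption spreads from them along links that transmit independently at random.

The timing of the treatments matters. A \textit{static} planner commits to all of them at once. An \textit{adaptive} planner waits for each cascade to end and directs the next treatment to the part of the network that has been missed \citep{gk}. Adaptive targeting is slow and requires repeated measurement, so one would like to know how much it can gain. The ratio of the two optimal welfare levels is the \textit{adaptivity gap}. Is this ratio bounded over all networks, and if so, is it small?

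The question was left open by \citet{cp}, and is listed as a main open problem by \citet{cpst} and \citet{ah}. The last of these papers shows that the gap is $O(\log N/\log\log N)$ on networks with $N$ units, and that its supremum is at least $(3+\sqrt5)/2\approx2.618$. We prove that the gap never exceeds
\[
\Gamma:=(1+2^{2/3})^{3/2}=4.1619\ldots
\]
No restriction is placed on the network, the transmission probabilities, or the budget. We do not determine the exact worst case, which lies between these two numbers.

The main difficulty is that different seeds use the same links. It is natural to imitate an adaptive rule by a lottery that treats each unit with the probability with which the rule treats it. The adaptive rule, however, selects a unit when its routes to the rest of the population are still unused, while the lottery may select it when they are not. We control this dependence by running the lottery once, deleting the adopters, and comparing the two rules again on the remaining network. An entropy inequality shows that the value of the lottery must fall by a definite amount in this step. We apply the inequality at the seeding intensity that is least favourable to the lottery. If the lottery performed too badly there, it would perform still worse on some smaller network, and induction rules this out.

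Our results are the following. (i) A single lottery gives \textit{every} unit at least $1/\Gamma>0.24$ times its adoption probability under a given adaptive rule (Theorem \ref{thm:unit}). (ii) A static planner whose budget is $\lambda$ times that of the adaptive planner secures the fraction
\begin{equation}\label{eq:g}
g(\lambda):=\frac{\lambda}{\big(1+(2\lambda)^{2/3}\big)^{3/2}}
\end{equation}
of the adaptive optimum (Theorem \ref{thm:gap}). Here $g(1)=1/\Gamma$, and the fraction is asymptotically exact as $\lambda\to0$. (iii) A static allocation that attains $1/\Gamma$ of the adaptive optimum, up to any additive error, can be computed in polynomial time (Proposition \ref{pro:algo}). No further factor $1-1/e$ is lost.

\subsection{Literature Review}

Our work connects influence maximization, adaptivity gaps in stochastic optimization, and correlation inequalities in percolation.

\citet{kkt} proves that expected adoption is submodular in the seed set, so the greedy algorithm attains $1-1/e$ of the static optimum \citep{nwf}. \citet{gk} introduces the adaptive problem and shows that, with full-adoption feedback, an adaptive greedy rule attains $1-1/e$ of the adaptive optimum. Neither result compares the two optima. \citet{cp} obtains constant gaps for arborescences and one-directional bipartite graphs, and \citet{dpv23} gives the bound $\lceil N^{1/3}\rceil$ for general networks. Constant bounds on general networks are known under myopic feedback, where only the links leaving the seeds are observed \citep{pc,dpv21}. They do not apply to a planner who sees whole cascades.

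The closest paper is \citet{ah}. Besides the two bounds quoted above, it proves a bound of $2$ for bi-directed forests and of $5\sqrt k$ for undirected networks with budget $k$. It also shows that the worst-case gap equals the worst-case loss from sampling independently according to an adaptive rule's seed probabilities. We take from its depletion argument the device of seeding a static batch and studying the network that remains. That argument repeats batches until no influential unit is left and charges each batch a full static optimum, so its bound grows with the number of batches. We instead measure how much one batch lowers the value of the static problem.

Adaptivity gaps were introduced by \citet{dgv}. For submodular objectives with independent item outcomes, \citet{an} proves the tight bound $e/(e-1)$ under matroid constraints by comparing an adaptive rule with a Poisson process, and \citet{bsz} treats more general constraints. We also use a Poisson comparison, but cascades from different seeds are dependent, so these results do not cover our setting. The concavity of Poisson rounding for coverage functions, on which our algorithm relies, is due to \citet{dry}.

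Finally, we use two tools from the study of random graphs. One is the backward search from a unit, which \citet{bbcl} made central to influence maximization algorithms. The other is the conditional correlation inequality of \citet{bk}; see also \citet{bhk}. We include a proof of the directed version that we need.

\textit{Outline}.\quad Section \ref{sec:model} describes the model. Section \ref{sec:unit} states the guarantee for a single unit, and Section \ref{sec:alloc} derives the welfare bounds and the algorithm. Section \ref{sec:theory} develops the argument behind the guarantee. Section \ref{sec:ext} covers other constraints, and Section \ref{sec:conc} concludes. Proofs are collected in Appendices \ref{app:lemmas} to \ref{app:prelim}, and Appendix \ref{app:prev} states the results that we quote.

\section{Model}\label{sec:model}

\subsection{Setup}

The population is $\N=\{1,\dots,N\}$. A directed network $G$ on $\N$ has a set $\mathcal E$ of links $e=(i,j)$ with $i\ne j$. We call $i$ the tail of $e$ and $j$ its head.

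\medskip
\noindent\textbf{Transmission}:\quad Each link $e$ is \textit{live} with a known probability $p_e\in[0,1]$ and \textit{dead} otherwise, independently across links. We write $\omega$ for the vector of link states. If the set $S\subseteq\N$ is treated, the set of adopters $C(S)$ consists of the units that can be reached from $S$ along live links, including $S$ itself.

\medskip
\noindent\textbf{Actions}:\quad A static rule chooses $S$ without observing $\omega$. An adaptive rule $\pi$ treats distinct units one at a time and may stop at any point. It may use private randomness that is independent of $\omega$. Let $D$ be the random set that it treats, and define
\[
x_i:=\Pr(i\in D),\qquad a_t:=\Pr\big(t\in C(D)\big).
\]

\noindent\textbf{Information}:\quad Before each choice, an adaptive rule observes the state of every link whose tail has adopted. This is \textit{full-adoption feedback}. Our upper bounds also hold for rules that observe less.

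\medskip
\noindent\textbf{Welfare}:\quad Given weights $w_t\ge0$ that sum to one,
\[
W(S):=\sum_{t\in\N}w_t\Pr\big(t\in C(S)\big),\qquad W(\pi):=\sum_{t\in\N}w_ta_t .
\]
Equal weights give the usual influence maximization objective.

\begin{definition}[\textbf{Adaptivity Gap}]
For an integer $k\ge1$, let $\Stat_k:=\max_{|S|\le k}W(S)$, and let $\Adap_k$ be the supremum of $W(\pi)$ over adaptive rules with $\E|D|\le k$. The adaptivity gap is $\Adap_k/\Stat_k$.
\end{definition}

The adaptive planner has to meet the budget only in expectation. This makes an upper bound on the gap stronger.

\subsection{Equilibrium and Residual Networks}

Suppose that a unit adopts when it is treated or when an adopter has a live link to it. The set $C(S)$ is the least equilibrium of this monotone system. Whether it equals a given set can therefore be checked without looking at the links of non-adopters.

For $U\subseteq\N$, let $G-U$ be the network obtained by deleting $U$ and all links with an endpoint in $U$. Let $C^U(T)$ be the set reachable from $T\setminus U$ along live links of $G-U$. Define the \textit{reverse sets}
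\[
R_t:=\{i:t\in C(\{i\})\},\qquad R_t^U:=\{i\notin U:t\in C^U(\{i\})\}\quad(t\notin U).
\]
Thus $R_t^U\subseteq R_t$, and $t$ adopts exactly when some unit of $R_t$ is treated.

\begin{lemma}[\textbf{Residual Network}]\label{lem:markov}
Let $S$ be a random set independent of $\omega$. The event $\{C(S)=U\}$ is independent of the links with tail outside $U$. On this event, $C(T)\setminus U=C^U(T)$ for every $T\subseteq\N$, and $R_t=R_t^U$ for every $t\notin U$.
\end{lemma}

The proof is in Appendix \ref{app:markov}.

\section{Counterfactual Analysis for a Single Unit}\label{sec:unit}

Fix an adaptive rule with treatment probabilities $x$. For $\lambda>0$, the \textit{lottery} $S_\lambda$ contains each unit $i$ with probability $1-e^{-\lambda x_i}$, independently across units and independently of $\omega$ and of the rule. Write $x(R):=\sum_{i\in R}x_i$. Conditioning on $\omega$ gives
\begin{equation}\label{eq:F}
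F_t(\lambda):=\Pr\big(t\in C(S_\lambda)\big)=\E\big[1-e^{-\lambda x(R_t)}\big].
\end{equation}
Our main result bounds what any unit can lose when the lottery replaces the rule.

\begin{theorem}[\textbf{Unit-Level Guarantee}]\label{thm:unit}
For every network, every adaptive rule, every unit $t$ and every $\lambda>0$,
\[
F_t(\lambda)\ \ge\ g(\lambda)\,a_t ,
\]
where $g$ is defined in Eq.\,\eqref{eq:g}.
\end{theorem}

Section \ref{sec:theory} sets out the argument, and Appendix \ref{app:unit} completes it. The lottery does not depend on $t$, so the guarantee holds for all welfare weights at once.

\section{Treatment Allocation}\label{sec:alloc}

The number of units treated by $S_\lambda$ is random. A fixed number of independent draws does at least as well, which gives a bound under a hard budget.

\begin{theorem}[\textbf{Adaptivity Gap}]\label{thm:gap}
For every network and all integers $k,\ell\ge1$,
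\[
\Stat_\ell\ \ge\ g(\ell/k)\,\Adap_k .
\]
In particular, $\Adap_k\le\Gamma\,\Stat_k$, where $\Gamma=(1+2^{2/3})^{3/2}<4.17$.
\end{theorem}

The proof is in Appendix \ref{app:gap}. Together with the lower bound of \citet{ah}, stated as Lemma \ref{lem:lower}, the theorem places the worst-case adaptivity gap in the interval $[2.618,\,4.162]$.

\begin{remark}
In a network with no links, equal weights and $\ell\le k\le N$, we have $\Stat_\ell=(\ell/k)\Adap_k$. Since $g(\lambda)/\lambda\to1$ as $\lambda\to0$, Theorem \ref{thm:gap} is asymptotically exact when the static budget is a small share of the adaptive one.
\end{remark}

The static greedy algorithm attains $(1-1/e)\Stat_k$ \citep{kkt}. Because $\Gamma/(1-1/e)<6.59$, we obtain the following answer to a question of \citet{cpst}.

\begin{corollary}[\textbf{Greedy Targeting}]
No adaptive rule with budget $k$, including the adaptive greedy rule, attains more than $6.59$ times the welfare of the static greedy algorithm with budget $k$.
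\end{corollary}

\subsection{Implementation}

The planner does not know the treatment probabilities of an optimal adaptive rule, but does not need them. The expression in Eq.\,\eqref{eq:F} is concave in $x$ and can be maximized directly. Given integers $n,\tau\ge1$, we proceed in three steps.

\begin{enumerate}
\item Simulate $n$ independent copies of $\omega$, with reverse sets $R_t^{(1)},\dots,R_t^{(n)}$, and set
\[
\hat H(y):=\frac1n\sum_{j=1}^n\sum_{t\in\N}w_t\Big(1-e^{-y(R_t^{(j)})}\Big).
\]
\item Start from $y^0=0$. For $s=0,\dots,\tau-1$, choose a unit $i$ that maximizes $\partial\hat H(y^s)/\partial y_i$, and set $y^{s+1}=(1-\gamma_s)y^s+\gamma_sk\mathbf e_i$. Here $\gamma_s=2/(s+2)$ and $\mathbf e_i$ is the $i$th coordinate vector.
\item Draw $k$ units independently from the distribution $y^\tau/k$, and treat the set $\hat S$ of units drawn.
\end{enumerate}

Step (ii) is the method of \citet{fw}.

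\begin{proposition}[\textbf{Performance Guarantee}]\label{pro:algo}
The set $\hat S$ has at most $k$ units, and
\[
\E\big[W(\hat S)\big]\ \ge\ \frac{\Adap_k}{\Gamma}-\sqrt{\frac{2(N+1)\ln2}{n}}-\frac{2k^2}{\tau+2}.
\]
\end{proposition}

The proof is in Appendix \ref{app:algo}. The two error terms come from simulation and from optimization. Their sum is at most $\varepsilon$ for $n=O(N/\varepsilon^2)$ and $\tau=O(k^2/\varepsilon)$.

\section{Theoretical Analysis}\label{sec:theory}

Throughout this section we fix the rule $\pi$ and the unit $t$, and drop the subscript $t$ from $a_t$, $F_t$, $R_t$ and $R_t^U$. Let $Y:=x(R)$, so that $F(\lambda)=\E[1-e^{-\lambda Y}]$.

\subsection{Extreme Intensities}

We have $F(\lambda)/\lambda\to\E[Y]$ as $\lambda\to0$, and $F(\lambda)\to\Pr(Y>0)$ as $\lambda\to\infty$. The next lemma shows that the lottery performs well at both extremes.

\begin{lemma}\label{lem:ends}
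$a\le\E[Y]$ and $a\le\Pr(Y>0)$.
\end{lemma}

The proof is in Appendix \ref{app:ends}. Since $g(\lambda)/\lambda\to1$ at zero and $g(\lambda)\to1/2$ at infinity, any violation of Theorem \ref{thm:unit} is worst at an interior intensity.

\subsection{One Round of Seeding}

Fix $\lambda>0$ and let $C:=C(S_\lambda)$. Define
\[
q_U:=\Pr(C=U),\qquad \U:=\{U\subseteq\N\setminus\{t\}:q_U>0\}.
\]
Conditional on $C=U$, the rule $\pi$ induces an adaptive rule on $G-U$. On average, these rules use no more treatments than $\pi$, and lose at most $F(\lambda)$ in adoption probability.

\begin{lemma}[\textbf{Residual Rules}]\label{lem:rules}
For each $U\in\U$ there is an adaptive rule on $G-U$, with treatment probabilities $x^U$ and adoption probability $a^U$ at $t$, such that
\[
\sum_{U\in\U}q_Ux_i^U\le x_i\quad\text{for all }i,\qquad \sum_{U\in\U}q_Ua^U\ge a-F(\lambda).
\]
Here $x_i^U:=0$ for $i\in U$. Moreover, $x^\emptyset=x$ and $a^\emptyset=a$.
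\end{lemma}

The proof is in Appendix \ref{app:rules}. The lottery built from the residual rule reaches $t$ with probability
\[
F^U(\lambda):=\E\big[1-e^{-\lambda x^U(R^U)}\big].
\]
We need an upper bound on the average of $F^U(\lambda)$, although $x^U$ may depend on $U$ in an arbitrary way. Convex duality separates the two. For $m\in(0,1]$ let
\[
\psi(m):=1-m+m\ln m .
\]
The tangent to the concave function $1-e^{-z}$ at $z=-\ln m$ gives
\begin{equation}\label{eq:tangent}
1-e^{-z}\le\psi(m)+mz\qquad\text{for all }z\ge0 .
\end{equation}
We apply this with $m=M_U$, where
\[
M:=e^{-\lambda Y},\qquad M_U:=\E\big[M\,\big|\,R^U\big].
\]
In the definition of $M_U$ the set $U$ is fixed and all links of $G$, including those leaving $U$, have their original law. With this choice, the coefficient of $x_i^U$ in the expected linear term of Eq.\,\eqref{eq:tangent} has an upper bound that does not depend on $U$. The other term is controlled by the following inequality, which is the central step of the paper.

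\begin{lemma}[\textbf{Entropy Contraction}]\label{lem:entropy}
\[
\sum_{U\in\U}q_U\,\E\big[\psi(M_U)\big]\ \le\ \frac12\,\E\big[(1-M)^2\big].
\]
\end{lemma}

The proof, in Appendix \ref{app:entropy}, reveals $R$ one link at a time and compares the increments of the two sides. Jensen's inequality alone would bound the left side by $\E[\psi(M)]$. Since $\psi(m)=\sum_{j\ge2}(1-m)^j/(j(j-1))$, the lemma says that one round of seeding removes all terms of order three and higher. The remaining quadratic term can be expressed through $F$ itself.

\begin{proposition}[\textbf{Value of the Residual Lottery}]\label{pro:drop}
For every $\lambda>0$,
\[
\sum_{U\in\U}q_UF^U(\lambda)\ \le\ F(\lambda)-\Big[\tfrac12F(2\lambda)-\lambda F'(\lambda)\Big].
\]
\end{proposition}

The proof is in Appendix \ref{app:drop}.

\subsection{The Least Favourable Intensity}

At an intensity that minimizes $F/g$, the function $F$ touches a multiple of $g$ from above. The bracket in Proposition \ref{pro:drop} is then at least the same multiple of the corresponding expression for $g$. The function $g$ was chosen to make that expression large enough.

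\begin{lemma}[\textbf{Comparison Function}]\label{lem:g}
For every $\lambda>0$, $\ \tfrac12g(2\lambda)-\lambda g'(\lambda)\ge g(\lambda)^2$.
\end{lemma}

The proof is in Appendix \ref{app:g}. At the least favourable intensity, one round of seeding therefore lowers the value of the lottery by at least $g(\lambda)F(\lambda)$. By Lemma \ref{lem:rules}, it lowers the value of the adaptive rule by at most $F(\lambda)$. If the ratio of the two values were below $g(\lambda)$, it would be strictly smaller on some residual network. Appendix \ref{app:unit} turns this into an induction on $N$.

\section{Extension}\label{sec:ext}

A planner may face separate quotas for villages or demographic groups. Such quotas are a special case of a matroid constraint on the treated set. Because Theorem \ref{thm:unit} involves only the treatment probabilities, the constant is unchanged.

\begin{proposition}[\textbf{Matroid Constraints}]\label{pro:matroid}
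Let $\mathcal M$ be a matroid on $\N$, and let $\pi$ be an adaptive rule whose treated set is always independent in $\mathcal M$. Then some independent set $S$ satisfies $W(\pi)\le\Gamma\,W(S)$.
\end{proposition}

The proof is in Appendix \ref{app:matroid}. Our bounds also cover undirected networks, since replacing each undirected edge by two independent opposite links changes neither the static nor the adaptive optimum \citep[Section 2]{ah}.

\section{Conclusion}\label{sec:conc}

In the independent cascade model, observing every cascade before choosing the next seed raises expected adoption by a factor of less than $4.17$, whatever the network. The comparison holds unit by unit, and a static allocation with this welfare guarantee can be computed from simulations.

The exact worst-case gap remains open. Our argument gives something away in two places. Proposition \ref{pro:drop} charges the residual rule for all the treatments of the original rule, including those that the first round has made useless. Lemma \ref{lem:entropy} ignores the amount by which restoring the links that leave $U$ lowers the probability that $t$ is missed. Sharper estimates at either step could narrow the distance to the lower bound $(3+\sqrt5)/2$.

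\newpage
\appendix
\begin{center}\Large Supplementary Materials\end{center}

\section{Lemmas}\label{app:lemmas}

\subsection{Proof of Lemma \ref{lem:markov}}\label{app:markov}
\begin{proof}
We have $C(S)=U$ if and only if $S\subseteq U$, every unit of $U$ is reachable from $S$ along live links inside $U$, and every link from $U$ to $\N\setminus U$ is dead. These conditions involve only $S$ and the links with tail in $U$. When they hold, a live path that meets $U$ cannot leave it. Hence every live path that ends outside $U$ lies in $G-U$, which gives both identities.
\end{proof}

\subsection{Proof of Lemma \ref{lem:ends}}\label{app:ends}
\begin{proof}
Condition on the private randomness of the rule. Consider a history at which the set of adopters is $U\not\ni t$ and the rule next treats $i$. This history is determined by the links with tail in $U$, and no live link leaves $U$. The treatment makes $t$ adopt exactly when $i\in R^U$. This has conditional probability $\Pr(i\in R^U)\le\Pr(i\in R)$.

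The histories at which $i$ is treated are disjoint events. Averaged over the private randomness, their total probability is $x_i$. Summing over histories and units gives $a\le\sum_ix_i\Pr(i\in R)=\E[Y]$.

For the second claim, almost surely every treated unit has $x_i>0$. If $t$ adopts, then $R$ contains a treated unit, and so $Y>0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rules}}\label{app:rules}
\begin{proof}
Fix $U\in\U$. By Lemma \ref{lem:markov} and its proof, conditional on $C=U$ the links of $G-U$ have their original law and are independent of the other links.

Define a rule on $G-U$ as follows. It privately draws the links with an endpoint in $U$ from their conditional law given $C=U$, and simulates $\pi$ on the completed network. Whenever $\pi$ treats a unit outside $U$, the rule treats that unit. To see that the simulation is feasible, suppose that $\pi$ has treated $T$ so far. It must be shown the links with tail in $C(T)$. Those with an endpoint in $U$ have been drawn privately. The others have their tail in $C(T)\setminus U=C^U(T)$, so they have been observed in $G-U$.

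The completed network has the law of $\omega$ given $C=U$. Therefore
\[
x_i^U=\Pr(i\in D\mid C=U)\quad(i\notin U),\qquad a^U=\Pr\big(t\in C(D)\mid C=U\big).
\]
Averaging gives $\sum_{U\in\U}q_Ux_i^U\le x_i$ and
\[
\sum_{U\in\U}q_Ua^U=\Pr\big(t\in C(D),\ t\notin C\big)\ge a-F(\lambda).
\]
Finally, $\{C=\emptyset\}=\{S_\lambda=\emptyset\}$ is independent of $\omega$ and of the rule, so $x^\emptyset=x$ and $a^\emptyset=a$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:entropy}}\label{app:entropy}
\begin{proof}
Write $S=S_\lambda$. For disjoint sets $U$ and $K$, let $\mathcal E(U,K)$ be the set of links from $U$ into $K$.

\medskip
\noindent\textbf{Step 1: Failure probabilities.} A \textit{state} is a pair $(K,P)$ with $t\in K\subseteq\N$ and $P\subseteq\mathcal E(\N\setminus K,K)$. Define
\[
A(K,P):=\big\{S\cap K=\emptyset\text{, and no live link of }P\text{ has its tail in }C^K(S)\big\},
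\]
and $m(K,P):=\Pr(A(K,P))$. This probability is positive because $\Pr(S=\emptyset)>0$. The event depends only on $S$, the links in $P$, and the links of $G-K$.

For a link $e\in P$ with tail $v$, put $K^+:=K\cup\{v\}$ and $P^-:=P\setminus\{e\}$. Let $P^+$ be obtained from $P$ by removing the links with tail $v$ and adding $\mathcal E(\N\setminus K^+,\{v\})$. We have $v\notin C^K(S)$ exactly when $v\notin S$ and no live link goes from $C^{K^+}(S)$ to $v$. In that case $C^K(S)=C^{K^+}(S)$. Hence
\begin{equation}\label{eq:Aplus}
A(K^+,P^+)=A(K,P^-)\cap\{v\notin C^K(S)\}=A(K,P)\cap\{v\notin C^K(S)\}.
\end{equation}
Conditioning on the state of $e$ now gives, for every state and every $e\in P$,
\begin{equation}\label{eq:mart}
m(K,P)=p_e\,m(K^+,P^+)+(1-p_e)\,m(K,P^-).
\end{equation}

\medskip
\noindent\textbf{Step 2: Backward search.} Fix an order on the links. Start from $K_0=\{t\}$ and $P_0=\mathcal E(\N\setminus\{t\},\{t\})$. In a state $(K,P)$ with $P\neq\emptyset$, reveal the first link $e\in P$. Move to $(K^+,P^+)$ if it is live and to $(K,P^-)$ if it is dead. If $P=\emptyset$, stay in the same state. Let $(K_s,P_s)$ be the state after $s$ steps. The following properties are preserved at each step:
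\begin{itemize}
\item every unit of $K_s$ reaches $t$ along revealed live links;
\item every revealed link has its head in $K_s$;
\item the links of $P_s$ are unrevealed, and all other links from $\N\setminus K_s$ into $K_s$ have been revealed to be dead.
\end{itemize}
No link is revealed twice, so at step $\bar s:=|\mathcal E|$ the state is $(R,\emptyset)$.

Given the history of the search, $S$ and the unrevealed links have their original law. By the properties above, on each history
\begin{equation}\label{eq:fail}
\{t\notin C\}=\{C\cap K_s=\emptyset\}=A(K_s,P_s),
\end{equation}
and $C=C^{K_s}(S)$ on this event. By Eq.\,\eqref{eq:mart}, $m_s:=m(K_s,P_s)$ is a martingale. It starts at $m_0=\Pr(t\notin C)$ and ends at $m_{\bar s}=e^{-\lambda x(R)}=M$.

\medskip
\noindent\textbf{Step 3: A second process.} For a state $(K,P)$ and a set $U$ disjoint from $K$, let $P_U:=P\cup\mathcal E(U,K)$. This restores the links from $U$ into $K$. Define
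\[
X_s:=\sum_{U\in\U}\one\{C=U\}\;\psi\Big(m\big(K_s,(P_s)_U\big)\Big).
\]
Each term is evaluated only on its event, where $U\cap K_s=\emptyset$ by Eq.\,\eqref{eq:fail}.

Since $(P_0)_U=P_0$, we have $\E[X_0]=m_0\psi(m_0)$. Also $\psi(1)=\psi'(1)=0$ and $\psi''(m)=1/m\le1/m_0$ on $[m_0,1]$. Thus
\begin{equation}\label{eq:start}
\E[X_0]\le\tfrac12(1-m_0)^2 .
\end{equation}

To identify the final value, fix $U\in\U$. The event $\{R^U=K\}$ says that every unit of $K$ reaches $t$ inside $K$ and that all links from $\N\setminus(U\cup K)$ into $K$ are dead. It is independent of $A(K,\mathcal E(U,K))$, and on it the latter event coincides with $\{t\notin C\}$. Since $M=\Pr(t\notin C\mid\omega)$, it follows that
\[
M_U=\Pr(t\notin C\mid R^U)=m\big(R^U,\mathcal E(U,R^U)\big).
\]
By Lemma \ref{lem:markov}, $R=R^U$ on $\{C=U\}$, and $R^U$ is independent of that event. Therefore
\begin{equation}\label{eq:end}
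\E[X_{\bar s}]=\sum_{U\in\U}q_U\,\E[\psi(M_U)].
\end{equation}

\medskip
\noindent\textbf{Step 4: One increment.} Condition on a history of length $s$ with state $(K,P)$ and $P\ne\emptyset$. Let $e$ be the next link, $v$ its tail, and $p=p_e$. Put
\[
\alpha:=m(K,P^-),\qquad\beta:=m(K^+,P^+),
\]
so that $0<\beta\le\alpha$. The conditional variance of $m_{s+1}$ is $p(1-p)(\alpha-\beta)^2$.

Condition further on $C=U$. If $t\in U$, then $X_s=X_{s+1}=0$. If $t\notin U$ and $v\in U$, then $e$ is dead and $(P^-)_U=P_U$, so $X_{s+1}=X_s$.

In the remaining case, $t\notin U$ and $v\notin U$. The link $e$ is unrevealed and has its tail outside $U$, so it is still live with probability $p$. Restoring the links from $U$ commutes with both updates of the state. Put
\[
\alpha_U:=m\big(K,(P_U)^-\big),\qquad\beta_U:=m\big(K^+,(P_U)^+\big),
\]
so that $0<\beta_U\le\alpha_U$. By Eq.\,\eqref{eq:mart} applied to $(K,P_U)$, the conditional mean of $X_{s+1}-X_s$ is
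\begin{equation}\label{eq:jensen}
p\,\psi(\beta_U)+(1-p)\psi(\alpha_U)-\psi\big(p\beta_U+(1-p)\alpha_U\big)\ \le\ \frac{p(1-p)}2\cdot\frac{(\alpha_U-\beta_U)^2}{\beta_U}.
\end{equation}
The inequality holds because $\psi''\le1/\beta_U$ on $[\beta_U,\alpha_U]$.

We claim that
\begin{equation}\label{eq:mono}
\alpha_U\le\alpha,\qquad\frac{\beta_U}{\alpha_U}\ge\frac{\beta}{\alpha}.
\end{equation}
The first inequality follows from $P^-\subseteq(P_U)^-$. For the second, add two untreated units $o_1$ and $o_2$ to $G-K$. Redirect the links of $P^-$ into $o_1$ and the links of $P_U\setminus P$ into $o_2$. Merge parallel links into one link that is live when any of them is. Let $h(T)$ be the probability that the cascade of $S\setminus K$ in this network avoids $T$, and let $c:=\Pr(S\cap K=\emptyset)$. By Eq.\,\eqref{eq:Aplus},
\begin{align*}
\alpha&=c\,h(\{o_1\}),&\beta&=c\,h(\{o_1,v\}),\\
\alpha_U&=c\,h(\{o_1,o_2\}),&\beta_U&=c\,h(\{o_1,o_2,v\}).
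\end{align*}
Lemma \ref{lem:bk} gives $\beta\alpha_U\le\alpha\beta_U$, which proves Eq.\,\eqref{eq:mono}.

The function $(1-r)^2/r$ decreases on $(0,1]$. Hence Eq.\,\eqref{eq:mono} implies
\[
\frac{(\alpha_U-\beta_U)^2}{\beta_U}=\alpha_U\frac{(1-\beta_U/\alpha_U)^2}{\beta_U/\alpha_U}\le\frac{(\alpha-\beta)^2}{\beta},
\]
and the last expression does not depend on $U$. By Eqs.\,\eqref{eq:Aplus} and \eqref{eq:fail}, the event $\{t\notin C,\ v\notin C\}$ has conditional probability exactly $\beta$ given the history. Averaging Eq.\,\eqref{eq:jensen} over $U$ therefore yields
\begin{equation}\label{eq:step}
\E[X_{s+1}-X_s\mid\text{history}]\le\tfrac12\,p(1-p)(\alpha-\beta)^2=\tfrac12\operatorname{Var}(m_{s+1}\mid\text{history}).
\end{equation}

\medskip
\noindent\textbf{Step 5: Summation.} Both processes are constant once $P_s=\emptyset$. Summing Eq.\,\eqref{eq:step} over $s$ and using Eq.\,\eqref{eq:start},
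\[
\E[X_{\bar s}]\le\tfrac12(1-m_0)^2+\tfrac12\operatorname{Var}(M)=\tfrac12\,\E\big[(1-M)^2\big].
\]
By Eq.\,\eqref{eq:end}, this is the claim.
\end{proof}

\subsection{Proof of Lemma \ref{lem:g}}\label{app:g}
\begin{proof}
Let $b:=2^{2/3}-1$, so that $0.5874<b<0.5875$. Put $u=(2\lambda)^{2/3}$ and $r=\sqrt{u/(1+u)}\in(0,1)$. Direct computation gives
\[
g(\lambda)=\tfrac12r^3,\qquad\lambda g'(\lambda)=(1-r^2)g(\lambda),\qquad\tfrac12g(2\lambda)=(1+br^2)^{-3/2}g(\lambda).
\]
Let $d(r):=1-r^2+r^3/2$, which decreases from $1$ to $1/2$ on $[0,1]$. The claim is $(1+br^2)^{-3/2}\ge d(r)$, or equivalently
\[
L(r):=3\ln(1+br^2)+2\ln d(r)\le0 .
\]
We have $L(0)=L(1)=0$, and
\[
L'(r)=\frac{r\,Q(r)}{(1+br^2)\,d(r)},\qquad Q(r):=3r-4+b\,(6-10r^2+6r^3).
\]
The cubic $Q$ satisfies
\begin{align*}
Q(0)&=6b-4<0,&Q(0.4)&=4.784\,b-2.8>0,\\
Q(0.5)&=4.25\,b-2.5\in(-0.004,0),&Q(1)&=2b-1>0 .
\end{align*}
Its three roots therefore satisfy $0<r_1<0.4<r_2<0.5<r_3<1$, and $r_2$ is the only interior local maximum of $L$. It remains to show that $L(r_2)<0$.

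First,
\[
L(0.5)=\ln\Big[(1+b/4)^3(13/16)^2\Big]<\ln0.996<-0.004 .
\]
Next, $Q''(r)=b(36r-20)<0$ on $[r_2,0.5]$, so $Q\ge Q(0.5)>-0.004$ there. On the same interval $r<13/16\le(1+br^2)d(r)$, and hence $L'>-0.004$. The interval has length less than $0.1$, so $L(r_2)<L(0.5)+0.0004<0$.
\end{proof}

\section{Theorems and Propositions}\label{app:theorems}

\subsection{Proof of Proposition \ref{pro:drop}}\label{app:drop}
\begin{proof}
Fix $U\in\U$ and apply Eq.\,\eqref{eq:tangent} with $z=\lambda x^U(R^U)$ and $m=M_U$:
\[
F^U(\lambda)\le\E[\psi(M_U)]+\lambda\sum_ix_i^U\,\E\big[M_U\one\{i\in R^U\}\big].
\]
By the definition of $M_U$ and the inclusion $R^U\subseteq R$,
\[
\E\big[M_U\one\{i\in R^U\}\big]=\E\big[M\one\{i\in R^U\}\big]\le\E\big[M\one\{i\in R\}\big].
\]
Multiply by $q_U$ and sum over $U\in\U$. Lemmas \ref{lem:rules} and \ref{lem:entropy} give
\[
\sum_{U\in\U}q_UF^U(\lambda)\le\tfrac12\,\E\big[(1-M)^2\big]+\lambda\,\E[YM].
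\]
Finally, $\E[(1-M)^2]=2F(\lambda)-F(2\lambda)$ and $\E[YM]=F'(\lambda)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unit}}\label{app:unit}
\begin{proof}
We use induction on $N$. Assume that the theorem holds on all networks with fewer than $N$ units; for $N=1$ this assumption is empty. Fix a rule and a unit $t$. We may suppose that $a>0$. Then $F(\lambda)>0$ for all $\lambda>0$, by Lemma \ref{lem:ends}.

The function $F/(ag)$ is smooth on $(0,\infty)$. By Lemma \ref{lem:ends}, its limits at zero and at infinity are $\E[Y]/a\ge1$ and $2\Pr(Y>0)/a\ge2$. Suppose that it takes a value below one. Then it attains a global minimum $\rho<1$ at some $\lambda\in(0,\infty)$, and
\[
F(\lambda)=\rho a\,g(\lambda),\qquad F'(\lambda)=\rho a\,g'(\lambda),\qquad F(2\lambda)\ge\rho a\,g(2\lambda).
\]
Run one round of seeding at this intensity. Proposition \ref{pro:drop} and Lemma \ref{lem:g} give
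\begin{equation}\label{eq:upper}
\sum_{U\in\U}q_UF^U(\lambda)\le F(\lambda)-\rho a\,g(\lambda)^2=F(\lambda)-g(\lambda)F(\lambda).
\end{equation}
For every nonempty $U\in\U$, the induction hypothesis on $G-U$ gives $F^U(\lambda)\ge g(\lambda)a^U\ge\rho\,g(\lambda)a^U$. For $U=\emptyset$ we have $F^\emptyset(\lambda)=F(\lambda)=\rho\,g(\lambda)a^\emptyset$. By Lemma \ref{lem:rules},
\begin{equation}\label{eq:lowerb}
\sum_{U\in\U}q_UF^U(\lambda)\ge\rho\,g(\lambda)\big(a-F(\lambda)\big)=F(\lambda)-\rho\,g(\lambda)F(\lambda).
\end{equation}
Since $g(\lambda)F(\lambda)>0$, Eqs.\,\eqref{eq:upper} and \eqref{eq:lowerb} imply $\rho\ge1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}\label{app:gap}
\begin{proof}
Let $\pi$ satisfy $\sum_ix_i=\E|D|\le k$. Make $\ell$ independent draws, each of which returns unit $i$ with probability $x_i/k$ and nothing with the remaining probability. The set $S$ of units drawn has size at most $\ell$. For every $t$,
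\begin{equation}\label{eq:draws}
\Pr\big(t\in C(S)\big)=\E\Big[1-\big(1-x(R_t)/k\big)^\ell\Big]\ge\E\Big[1-e^{-(\ell/k)x(R_t)}\Big].
\end{equation}
By Theorem \ref{thm:unit}, the right side is at least $g(\ell/k)a_t$. Thus $\Stat_\ell\ge\E[W(S)]\ge g(\ell/k)W(\pi)$. Take the supremum over $\pi$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:algo}}\label{app:algo}
\begin{proof}
Let $\mathcal Y:=\{y\ge0:\sum_iy_i\le k\}$ and $H(y):=\sum_tw_t\E[1-e^{-y(R_t)}]$. Theorem \ref{thm:unit} with $\lambda=1$ gives $\max_{\mathcal Y}H\ge\Adap_k/\Gamma$.

\textit{Simulation.} Let $\hat W$ be the sample analogue of $W$, and put $\Delta:=\max_{S\subseteq\N}|\hat W(S)-W(S)|$. The values $H(y)$ and $\hat H(y)$ are the averages of $W$ and $\hat W$ over the same lottery, so $|\hat H(y)-H(y)|\le\Delta$ for all $y$. By Lemma \ref{lem:max}, $\E[\Delta]\le\sqrt{(N+1)\ln2/(2n)}$.

\textit{Optimization.} The function $\hat H$ is concave and has a nonnegative gradient, so the point $k\mathbf e_i$ chosen in step (ii) maximizes its linearization over $\mathcal Y$. For $y,y'\in\mathcal Y$ and any set $R$ we have $|y'(R)-y(R)|\le k$. Hence the second derivative of $\hat H$ in the direction $y'-y$ is at least $-k^2$ on $\mathcal Y$. The error $\delta_s:=\max_{\mathcal Y}\hat H-\hat H(y^s)$ therefore satisfies
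\[
\delta_{s+1}\le(1-\gamma_s)\delta_s+\gamma_s^2k^2/2 .
\]
Induction gives $\delta_s\le2k^2/(s+2)$ for $s\ge1$.

\textit{Rounding.} Since $\gamma_0=1$, the entries of $y^\tau$ sum to $k$. As in Eq.\,\eqref{eq:draws}, the conditional mean of $W(\hat S)$ given the simulations is at least
\[
H(y^\tau)\ge\max_{\mathcal Y}H-2\Delta-\frac{2k^2}{\tau+2}.
\]
Taking expectations completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pro:matroid}}\label{app:matroid}
\begin{proof}
The vector $x$ is an average of indicators of independent sets. Let $S'$ contain each unit $i$ independently with probability $x_i\ge1-e^{-x_i}$. The function $W$ is a nonnegative combination of functions $\one\{S\cap R\ne\emptyset\}$, so it is monotone and submodular. Monotonicity and Theorem \ref{thm:unit} give $\E[W(S')]\ge\E[W(S_1)]\ge W(\pi)/\Gamma$. Now apply Lemma \ref{lem:pipage}.
\end{proof}

\section{Preliminary Lemmas}\label{app:prelim}

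The following inequality and its proof are those of \citet{bk}, written for a directed network with random seeds.

\begin{lemma}[\textbf{Avoidance Probabilities}]\label{lem:bk}
In a finite directed network with independent links, let $S$ contain each unit independently, with arbitrary probabilities and independently of the links. Let $h(T):=\Pr(C(S)\cap T=\emptyset)$. Then, for all sets of units $T_1$ and $T_2$,
\[
h(T_1)\,h(T_2)\le h(T_1\cup T_2)\,h(T_1\cap T_2).
\]
\end{lemma}

\begin{proof}
We use induction on the number of units. Let $Z:=T_1\cap T_2$. If $Z=\emptyset$, the claim follows from Lemma \ref{lem:harris}, since both avoidance events are decreasing in the seeds and the live links.

Otherwise, let $h'$ be the corresponding function for $G-Z$. Let $\mu$ be the law of the set of units outside $Z$ that have a live link into $Z$. This is a product measure, and the set is independent of $S$ and of the links of $G-Z$. For every $T\supseteq Z$,
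\begin{equation}\label{eq:hrec}
h(T)=\Pr(S\cap Z=\emptyset)\sum_B\mu(B)\,h'\big((T\setminus Z)\cup B\big).
\end{equation}
Write $T_j':=T_j\setminus Z$. By the induction hypothesis and because $h'$ is decreasing,
\[
h'(T_1'\cup B_1)\,h'(T_2'\cup B_2)\le h'(T_1'\cup T_2'\cup B_1\cup B_2)\,h'(B_1\cap B_2).
\]
Also $\mu(B_1)\mu(B_2)=\mu(B_1\cup B_2)\mu(B_1\cap B_2)$. Lemma \ref{lem:ad} thus applies to the summands of Eq.\,\eqref{eq:hrec} for $T=T_1,\ T_2,\ T_1\cup T_2$ and $Z$, and gives the claim.
\end{proof}

\section{Results from Previous Literature}\label{app:prev}

\begin{lemma}[\citealp{harris}]\label{lem:harris}
Under a product measure on $\{0,1\}^J$, decreasing events $A_1$ and $A_2$ satisfy $\Pr(A_1\cap A_2)\ge\Pr(A_1)\Pr(A_2)$.
\end{lemma}

\begin{lemma}[\citealp{ad}]\label{lem:ad}
Let $f_1,\dots,f_4$ be nonnegative functions on the subsets of a finite set, with $f_1(B_1)f_2(B_2)\le f_3(B_1\cup B_2)f_4(B_1\cap B_2)$ for all $B_1,B_2$. Then $\sum_Bf_1(B)\sum_Bf_2(B)\le\sum_Bf_3(B)\sum_Bf_4(B)$.
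\end{lemma}

\begin{lemma}[Hoeffding's maximal inequality; see \citealp{massart}]\label{lem:max}
If each of $Z_1,\dots,Z_J$ is an average of $n$ independent random variables with values in $[0,1]$, then $\E\max_j|Z_j-\E Z_j|\le\sqrt{\ln(2J)/(2n)}$.
\end{lemma}

\begin{lemma}[\citealp{ccpv}]\label{lem:pipage}
Let $f$ be monotone and submodular, let $x$ lie in the convex hull of the indicators of the independent sets of a matroid, and let $S'$ contain each element $i$ independently with probability $x_i$. Then some independent set $S$ satisfies $f(S)\ge\E[f(S')]$.
\end{lemma}

\begin{lemma}[\citealp{ah}]\label{lem:lower}
The supremum of the adaptivity gap over directed networks and budgets is at least $(3+\sqrt5)/2$. This holds with equal weights and with adaptive rules that meet the budget in every realization.
\end{lemma}

\end{document}
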